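# The volume conjecture for hyperideal polyhedra, fully augmented links and highly twisted pretzel knots

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that, at Kashaev's root of unity, a planar quantum spin network with large colours is a sum of positive terms indexed by discrete angle structures. From this we prove the Costantino–Guéritaud–van der Veen volume conjecture for polyhedra. We also prove Kashaev's volume conjecture for every hyperbolic fully augmented link, and for hyperbolic knots of arbitrarily large volume.

## 1. Introduction

Put $\zeta=e^{i\pi/2N}$. Let $J_N(L)$ be the $N$-coloured Jones polynomial, normalised to be $1$ on the unknot and evaluated at the Kauffman variable $A=\zeta$. **Kashaev's conjecture** [Ka, MM] states that every hyperbolic link satisfies
$$\lim_{N\to\infty}\frac{2\pi}{N}\log|J_N(L)|=\operatorname{Vol}(S^3\setminus L).$$

Costantino, Guéritaud and van der Veen [CGV, §1.2] formulated an analogue for polyhedra. In the Klein model, let $P$ be a convex Euclidean polyhedron with trivalent 1-skeleton $\Gamma$, whose vertices lie outside the closed ball and whose edges all meet it. Let $\theta_e\in[0,\pi)$ be its interior dihedral angles. Let $P^{\rm tr}$ be its truncation by the polar planes of the vertices.

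We measure colours by numbers of strands. The unitary spin network is $\langle\Gamma,a\rangle^U=\langle\Gamma,a\rangle/\prod_v\sqrt{\Theta_v}$, where $\Theta_v$ is the theta network of the colours at $v$. Write $\operatorname{ev}$ for the leading Laurent coefficient at $A=\zeta$. The **volume conjecture for polyhedra** states that, for $a_e=2\lfloor N(\pi+\theta_e)/2\pi\rfloor$,
$$\lim_{N\to\infty}\frac{\pi}{N}\log\big|\operatorname{ev}\langle\Gamma,a\rangle^U\big|=\operatorname{Vol}P^{\rm tr}.\tag{1}$$

### Previous results

Conjecture (1) was known for graphs obtained from the tetrahedron by repeatedly replacing a vertex with a triangle [Co, CGV]. These networks are products of $6j$-symbols. The cube is singled out in [CGV] as a case not covered.

Kashaev's conjecture is known for hyperbolic knots with at most seven crossings [Oh] and for twist knots [CZ]. The preprint [Mu] treats double twist knots. All these knots have bounded volume. Van der Veen proved the conjecture for hyperbolic Whitehead chains [V1], and for odd $N$ for links augmented with sufficiently many parallel rings [V2]. The hyperbolic pieces in his examples are made of regular ideal octahedra. The Chen–Yang conjecture, at a different root of unity, is known for octahedral fully augmented links [IMP] and for long fillings of fundamental shadow links [MWYY].

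### New results

**Theorem 1.** *The volume conjecture for polyhedra is true. More generally, (1) holds for all admissible colourings with $a_e\ge N-1$ and $\pi a_e/N\to\pi+\theta_e$.*

Let $G$ be a 4-valent plane graph with $V$ vertices. At each vertex, call two opposite corners the *sides* and the other two the *ends*. Stretching each vertex into an edge that separates its two sides gives a trivalent graph $\Gamma$. We call $G$ a *template* if $\Gamma$ is the 1-skeleton of a convex polyhedron. Let $P_0$ be the truncated polyhedron of $\Gamma$ with all $\theta_e=0$. It is ideal and right-angled.

For $t\in\mathbb Z^V$, form $K(G,t)$ by replacing each vertex $v$ with two strands running from end to end with $t_v$ half twists. Form $L(G,t)$ by adding a ring around each such pair. The links $L(G,t)$ are hyperbolic of volume $2\operatorname{Vol}P_0$, and every hyperbolic fully augmented link has this form [AT, Pu].

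**Theorem 2.** *For every template $G$ and every $t$, the link $L=L(G,t)$ satisfies*
$$|J_N(L)|\sim\omega\,N^{3/2}\exp\Big(\frac N{2\pi}\operatorname{Vol}(S^3\setminus L)\Big)\tag{2}$$
*for some $\omega>0$, as $N\to\infty$ through all integers.*

**Theorem 3.** *Let $G$ be either*

*(a) the template of the pretzel links with $n\ge3$ columns, or*

*(b) any simple 3-connected 4-valent plane graph, with sides chosen to maximise $\operatorname{Vol}P_0$.*

*There is $t_0(G)$ such that $K(G,t)$ is hyperbolic and satisfies (2) whenever all $|t_v|\ge t_0(G)$.*

Changing the parity of $t_v$ where two components meet merges them, so each family contains infinitely many knots. As all $|t_v|\to\infty$, their volumes tend to $2\operatorname{Vol}P_0\ge2(V-1)v_8$ [FKP], where $v_8=8\Lambda(\pi/4)$. Thus Kashaev's conjecture holds for knots of arbitrarily large volume. Theorem 3 does not cover every template, and we do not study the phase of $J_N$.

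### Method

Pan and Wong [PW] analyse the discrete Chebyshev polynomials, which are Hahn polynomials, as follows. They replace an awkward ratio of factorials by a beta integral and the remaining sum by a contour integral. This gives a multiple integral of an explicit product, whose saddle points they find one variable at a time.

A planar spin network is a contraction of $q$-Hahn polynomials. We make the analogous replacement for every binomial and reciprocal binomial in it. At $\zeta$ the integrals become finite sums, and a degree count removes all cancellation. The two-stage saddle analysis of [PW] reappears in Section 6.

A similar count occurs in Yokota's study of Kashaev's $R$-matrix [Yo]. We also use Rivin's variational principle [Ri], Newton expansions in the manner of Habiro and Masbaum [Ma], and Ohtsuki's strategy of localising a state sum near its saddle point [Oh].

### Notation

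Put $q=A^2$, $\{k\}=(q^k-q^{-k})/i$ and ${n\brack k}=\{n\}!/(\{k\}!\{n-k\}!)$. At $\zeta$ we have $\{k\}=2\sin(\pi k/N)$ and
$$\{k\}!\,\{N-1-k\}!=N\qquad(0\le k<N).\tag{3}$$
Let $\Lambda(\alpha)=-\int_0^\alpha\log|2\sin s|\,ds$. We use two standard estimates (see [Oh]). First,
$$\log|\operatorname{ev}\{k\}!|=-\tfrac N\pi\Lambda(\pi k/N)+O(\log N)\qquad(0\le k<2N).\tag{4}$$
Second, the quantum dilogarithm interpolates $\{k\}!$ holomorphically in $k$, preserving $\{k\}!=\{k\}\{k-1\}!$. With $\alpha=\pi k/(N-1)$,
$$1/\{k\}!=N^{-1/2}\big(\kappa(\alpha)+O(1/N)\big)e^{N\Lambda(\alpha)/\pi}\tag{5}$$
locally uniformly in $0<\operatorname{Re}\alpha<\pi$. Here $\kappa$ is holomorphic and nowhere zero, and $\Lambda$ is continued analytically.

Standard skein formulas are taken from [KL].

## 2. A positive formula for planar networks

Let $G$ be a connected loopless plane graph with $E$ edges, whose faces are bounded by simple cycles. Assign an integer $n_{vf}\ge0$ to each corner $(v,f)$. Require that, at both ends of each edge $e$, the two adjacent corners have the same sum $a_e$. Draw $n_{vf}$ parallel arcs through each corner and put the Jones–Wenzl projector of size $a_e$ on each edge. Let $\langle G\rangle$ be the resulting Kauffman bracket. For trivalent $G$ this is the usual spin network.

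Call the $E+2$ vertices and faces of $G$ *nodes*. Join $v$ to $f$ by a *bond* for each corner, and join the two faces adjacent to each edge by a bond. The bonds cut the sphere into $2E$ triangles $(v,f,f')$, one for each end of an edge.

Assume $n_{vf}\le N-1\le a_e$, and label the bonds by
$$d_{vf}=N-1-n_{vf},\qquad d_e=a_e-(N-1).$$
These labels are nonnegative and **sum to $N-1$ around every triangle**.

Choose a triangle $(v_0,f_0,f_1)$ at an end of an edge $e_0$, and take $f_0$ to be the unbounded face. Call its three nodes *fixed* and the other $E-1$ nodes *free*. Let $\mathcal B$ be the set of bonds other than its three sides. Then
$$\sum_{\ell\in\mathcal B}d_\ell=(N-1)(E-1).\tag{6}$$

A *discrete angle system* assigns an integer $k_{y,\ell}\ge0$ to each end $y$ of each $\ell\in\mathcal B$, such that:

- the two integers on $\ell$ sum to $d_\ell$;
- the integers at each free node sum to $N-1$;
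- the integers at fixed nodes are $0$.

Put $a_0=a_{e_0}$ and
$$\langle G\rangle'=(-1)^{a_0}\frac{\{1\}}{\{a_0+1\}}\langle G\rangle,\qquad Z=\sum_{k}\prod_{y,\ell}\frac1{\{k_{y,\ell}\}!}\bigg|_{A=\zeta}.$$
The sum runs over all discrete angle systems. Every term is positive.

**Proposition 4.** *The function $\langle G\rangle'\prod_{e\ne e_0}\{a_e\}!$ is regular at $\zeta$, with value*
$$\pm N^{2E-2}\,Z\prod_{e\ne e_0}\{d_e\}!.$$
*The sign is $+$ if all vertices have even degree.*

*Proof.* **Step 1: a height model.** Let $q=e^{i\hbar}$ be generic and close to $e^{i\pi/N}$. Compute the bracket by summing over orientations of the arcs. An arc that turns through the angle $2\pi\tau$ has weight $e^{i(\pi+\hbar)\tau}$, so a loop has the correct value $-q-q^{-1}$.

For a word $\epsilon\in\{\uparrow,\downarrow\}^a$ put
$$w(\epsilon)=A^{\#(\uparrow\text{ before }\downarrow)-\#(\downarrow\text{ before }\uparrow)}.$$
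On the span of the words with $k$ up arrows, the vectors killed by all caps are the multiples of $w$. The same holds for covectors and cups, and $\sum w(\epsilon)^2={a\brack k}$. The projector fixes $w$, so its matrix on this span is $w(\epsilon)w(\epsilon')/{a\brack k}$.

An orientation determines integer heights $h_y$ on the nodes: set $h_{f_0}=0$, and let the height rise by $1$ on crossing an arc from its right to its left. Let $m_\ell$ be the height difference along $\ell$. Its sign will not matter.

Cutting $e_0$ open gives $\langle G\rangle'$ times a projector. We may therefore keep only the states in which all strands of $e_0$ run anticlockwise around $f_1$. In these states $h_{f_1}=a_0$ and $h_{v_0}=n_{v_0f_0}$. We obtain
$$e^{i(\pi+\hbar)a_0}\langle G\rangle'=\sum_h e^{i(\pi+\hbar)T}q^{S}\prod_{(v,f)}{n_{vf}\brack (n_{vf}+m_{vf})/2}\prod_e{a_e\brack (a_e+m_e)/2}^{-1},\tag{7}$$
where
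$$T=\sum_fh_f+\sum_v\Big(1-\frac{\deg v}2\Big)h_v,\qquad S=\frac14\sum_{(v,f,f')}\big[n_{vf'}(h_f-h_v)+n_{vf}(h_{f'}-h_v)\big].$$

Here $T$ is the total turning. Indeed, the arcs around a bounded face make one full turn, while the region at $v$ also makes a half turn at each adjacent projector. In the factors $w$, pairs of arrows within one corner produce the corner binomials. Pairs from adjacent corners produce $q^S$. The binomials of the three bonds outside $\mathcal B$ equal $1$.

**Step 2: every weight becomes a polynomial.** Multiply (7) by $\prod_{e\ne e_0}\{a_e\}!$. This clears the denominators, so we may set $A=\zeta$. Define
$$H_d(x,x')=\prod_{j=1}^d\big(q^{j-(d+1)/2}x+q^{(d+1)/2-j}x'\big)=\{d\}!\sum_{k+k'=d}\frac{x^kx'^{k'}}{\{k\}!\{k'\}!}.\tag{8}$$
The second equality is the $q$-binomial theorem. Put $x_y=q^{h_y}$. For a bond $yz$ with label $d$ and height difference $m$, let
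$$\Pi=\prod_{j=1}^d2\cos\frac{\pi(m+2j-d-1)}{2N}=q^{-d(h_y+h_z)/2}H_d(x_y,x_z).$$
By (3), the weight of a corner, with $k=(n+m)/2$, is
$${n\brack k}=\frac1{\{d\}!}\prod_{j=1}^d\{k+j\}=\frac{\Pi}{\{d\}!}.$$
The weight of an edge, with $k=(a+m)/2$, is
$$\{k\}!\{a-k\}!=N\prod_{j=0}^{d-1}\{k-j\}=N\,\Pi.$$
In this last identity both sides vanish unless $d\le k\le N-1$.

We now collect the powers of $q$. In a triangle $(v,f,f')$ with edge $e$ we have $n_{vf'}=d_e+d_{vf}$. Hence
$$S-\tfrac12\sum_{\text{all bonds }yz}d_{yz}(h_y+h_z)=-\tfrac{N-1}2\sum_v\deg(v)h_v.$$
The three bonds outside $\mathcal B$ contribute $(N-1)h_{v_0}$ to $\frac12\sum d_{yz}(h_y+h_z)$. The total exponent of $q$ is therefore
$$(N+1)\sum_yh_y+(N-1)h_{v_0}-N\sum_v\deg(v)h_v.$$
In the first two terms, the fixed nodes contribute $(N+1)a_0$ modulo $2N$. This cancels the factor on the left of (7). The last term gives a sign. That sign is constant because the parities of the heights are fixed, and it is $+$ if all degrees are even.

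So the required value is
$$\pm N^{E-1}\prod_{e\ne e_0}\{d_e\}!\ \sum_h\ \prod_{y\text{ free}}x_y^{1-N}\prod_{yz\in\mathcal B}\frac{H_{d_{yz}}(x_y,x_z)}{\{d_{yz}\}!}.\tag{9}$$

**Step 3: the heights may be taken modulo $2N$.** We claim that each free $h_y$ in (9) may run independently over the $N$ residues modulo $2N$ of its parity.

A factor $H_d$ is nonzero exactly when its height difference is congruent to an integer $m$ with $|m|\le N-1-d$. This $m$ is unique. Around a triangle not containing the bond of $e_0$, the three oriented lifts sum to a multiple of $2N$. Their sum has absolute value at most $2N-2$, so it is zero. Around $(v_0,f_0,f_1)$ the prescribed differences also sum to zero. One triangle remains, and it closes up because the surface is a sphere.

Hence every nonzero term lifts to a unique height function with $|m_{vf}|\le n_{vf}$. This proves the claim.

**Step 4: degree count.** Summing over $h_y$ kills a monomial of $\prod H_d$ unless its degree in $x_y$ is congruent to $N-1$ modulo $N$. A surviving monomial thus has degree at least $N-1$ in each of the $E-1$ free variables. By (6), it equals $\prod_{y\text{ free}}x_y^{N-1}$. By (8), the sum in (9) is therefore $N^{E-1}Z$. ∎

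As a check, for the tetrahedron with all colours $N-1$ the proposition gives $|\langle G\rangle'|=\sum_k{(N-1)/2\brack k}^4$, in agreement with [V2].

## 3. Rivin's inequality

Let $Q$ be a convex ideal polyhedron in upper half-space with a vertex at $\infty$. Call a face or edge *finite* if it does not contain $\infty$. The finite faces project to a tiling of a convex polygon, so they are connected through edges.

For a side $\ell$ of a finite face $y$, let $\varphi^0_{y,\ell}\in(0,\pi)$ be the angle between $y$ and the vertical half-plane above $\ell$. The following facts are standard [Th, Ch. 7; Ri]:
$$\sum_\ell\varphi^0_{y,\ell}=\pi,\qquad\sum_y\varphi^0_{y,\ell}=\delta^0_\ell,\qquad L_\ell=2R_y\sin\varphi^0_{y,\ell},\qquad\operatorname{Vol}Q=\sum\Lambda(\varphi^0_{y,\ell}).$$
Here $\delta_\ell^0$ is the dihedral angle, $L_\ell$ is the Euclidean distance between the endpoints of $\ell$, and $R_y$ is the radius of $y$.

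We also allow a supporting plane along an edge to count as a two-sided face. Each of its sides borders one true face, and angles at that side are measured through $Q$ to the half-plane farther from that true face. The four identities remain valid.

**Lemma 5** (after Rivin). *The function $\sum_{i=1}^m\Lambda(\varphi_i)$ is concave on the simplex $\varphi_i\ge0$, $\sum\varphi_i=\pi$. For $m\ge3$ its Hessian is negative definite in the interior. Consequently, if $\varphi\ge0$ has sum $\pi$ on each finite face, and $\delta_\ell=\sum_y\varphi_{y,\ell}$, then*
$$\sum\Lambda(\varphi_{y,\ell})\le\operatorname{Vol}Q-\sum_{\ell\text{ finite}}(\delta_\ell-\delta^0_\ell)\log L_\ell.\tag{10}$$

*Proof.* For $m=2$ the function is zero. For $m\ge3$ the Hessian is $-\sum X_i^2\cot\varphi_i$ on the space $\sum X_i=0$. This is negative definite if no angle is obtuse. If $\varphi_1>\pi/2$ and $X\neq0$, then
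$$X_1^2\le\Big(\sum_{i>1}\tan\varphi_i\Big)\sum_{i>1}X_i^2\cot\varphi_i<\tan(\pi-\varphi_1)\sum_{i>1}X_i^2\cot\varphi_i,$$
which gives the same conclusion.

The right side of (10) is the tangent plane at $\varphi^0$. Indeed $\Lambda'(\varphi^0_{y,\ell})=\log R_y-\log L_\ell$, and the terms in $\log R_y$ cancel on each face. ∎

## 4. Proof of Theorem 1

Write $\rho(X)=\lim\frac\pi N\log|\operatorname{ev}X|$.

Let $Q$ be the convex hull of the points where the edges of $P$ meet the sphere. It is obtained from $P$ by cutting a tetrahedron off each vertex. Its faces, edges and vertices correspond to the nodes, bonds and triangles of Section 2, except that an edge with $\theta_e=0$ shrinks to a point.

The three planes $v,f,f'$ through an ideal vertex make angles that sum to $\pi$. This also holds when $f$ and $f'$ are parallel. At a vertex $v$ with angles $\theta_1,\theta_2,\theta_3$, the corner bonds therefore have angles
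$$\delta_i=\theta_i+\tfrac12(\pi-\theta_1-\theta_2-\theta_3)\in(0,\pi).$$
The labels $d_\ell$ satisfy the same equations with $N-1$ in place of $\pi$. Hence $\pi d_\ell/N\to\delta^0_\ell$, and Proposition 4 applies for large $N$.

**Claim: $\rho(Z)=\operatorname{Vol}Q$.** Put the vertex $(v_0,f_0,f_1)$ at $\infty$. The finite faces are then the free nodes, with one exception: if $\theta_{e_0}=0$, the other end $v_1$ of $e_0$ is vertical too. The integers at $v_1$ are forced to be $d_{v_1f_0},d_{v_1f_1},d_{e_0}$. In the exceptional case their limiting angles have the form $\delta,\pi-\delta,0$, which contribute nothing to $\sum\Lambda$.

*Upper bound.* The sum $Z$ has polynomially many terms. Any limit of the rescaled systems $\pi k/N$ satisfies the hypotheses of (10) with $\delta=\delta^0$. By (4), the growth rate is at most $\operatorname{Vol}Q$.

*Lower bound.* Since the terms are positive, one good term suffices. Choose a spanning tree of the finite faces. On bonds outside the tree, use the forced values where there are any. Otherwise split $d_\ell$ into nonnegative integers within $o(N)$ of $N\varphi^0/\pi$, taking $\varphi^0=0$ on edges with $\theta_e=0$.

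Now solve the node equations along the tree, starting from the leaves. The equation at the root follows from (6). The values on the tree are $N\varphi^0/\pi+o(N)$, so they are positive for large $N$. By (4), this term has growth rate $\operatorname{Vol}Q$. The claim follows.

In particular $Z\ne0$. Since $\rho(\{a_e\}!)=\rho(\{d_e\}!)$, Proposition 4 gives $\rho(\langle\Gamma,a\rangle)=\operatorname{Vol}Q$.

It remains to account for the normalisation. With $\sigma=n_1+n_2+n_3$,
$$\Theta(a_1,a_2,a_3)=(-1)^\sigma\frac{\{\sigma+1\}!\{n_1\}!\{n_2\}!\{n_3\}!}{\{1\}\{a_1\}!\{a_2\}!\{a_3\}!}.\tag{11}$$
By (4),
$$\rho(\Theta_v)=\sum_i\Lambda(\theta_i)+\sum_i\Lambda(\delta_i)+\Lambda\Big(\frac{\pi-\theta_1-\theta_2-\theta_3}2\Big).$$
This is the volume of the ideal triangular prism with lateral angles $\theta_i$ [Le]. The formula extends to zero angles by continuity.

The polar planes cut $Q$ into $P^{\rm tr}$ and one piece for each vertex $v$. Reflecting that piece in its polar plane doubles it to this prism. Therefore
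$$\rho(\langle\Gamma,a\rangle^U)=\operatorname{Vol}Q-\tfrac12\sum_v\rho(\Theta_v)=\operatorname{Vol}P^{\rm tr}.\qquad∎$$

## 5. Proof of Theorem 2

### 5.1. An exact formula

Let $a=N-1$. For generic $q$, two strands of colour $a$ decompose into channels $c_j=2(a-j)$, where $0\le j\le a$. Put
$$\bar\jmath=a-j,\qquad d_j=a-2j,\qquad C_j=-q^{N+d_j}-q^{-N-d_j}.$$

Let $T_s$ be the planar tangle with four projectors, $s$ arcs in each end corner, and $u=a-s$ arcs in each side corner. It factors through two strands of colour $u$. So it acts on channel $j$ by $\Theta(a,a,c_j)/\Theta(u,u,c_j)$ if $s\le j$, and by $0$ otherwise. By (11), in both cases the eigenvalue is
$$\big(\{u\}!/\{a\}!\big)^2\prod_{i<s}(C_j-C_i).$$
By Newton interpolation, a tangle with eigenvalues $X_j$ equals
$$\sum_s\frac{\{a\}!^2}{\{u\}!^2}D_sT_s,\qquad D_s=\sum_{j=0}^a\frac{X_j}{\prod_{i\ne j}(C_j-C_i)}\prod_{i>s}(C_j-C_i).\tag{12}$$
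Here $D_s$ is the divided difference at $C_0,\dots,C_s$.

The ring has eigenvalues $r_j=(-1)^a\{N(N+d_j)\}/\{N+d_j\}$. Up to a factor of modulus one independent of $j$, a half twist has eigenvalues
$$\tau_j=(A^N/i)^{d_j}A^{d_j^2/2}.$$

Let $A\to\zeta$. Then $C_j$ and $C_{\bar\jmath}$ both tend to $2\cos(\pi d_j/N)$, and in the limit
$$\prod_{i=0}^a(2\cos\theta-C_i)=2\cos N\theta+2(-1)^N.\tag{13}$$
For $d_j\ne0$ we have $C_j-C_{\bar\jmath}=\{N\}\{d_j\}$, and $N+d_j$ is odd. Together with the expansion of (13) at its double root, this gives
$$\frac{r_j}{C_j-C_{\bar\jmath}}\to(-1)^N\frac{N+d_j}{\{d_j\}^2},\qquad\prod_{i\ne j,\bar\jmath}(C_j-C_i)\to(-1)^N\frac{N^2}{\{d_j\}^2}.$$
For $d_j=0$ we have $r_j\to N$ and $\prod_{i\neq j}(C_j-C_i)\to N^2$. So in all cases
$$\frac{r_j}{\prod_{i\ne j}(C_j-C_i)}\to\frac{N+d_j}{N^2}.\tag{14}$$
Moreover,
$$\prod_{i>s}(C_j-C_i)\to\prod_{i<u}\{j-i\}\{j+i+1\}=\frac N{\{j-u\}!\{\bar\jmath-u\}!},\tag{15}$$
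which is read as zero unless $u\le\min(j,\bar\jmath)$.

Take $X_j=r_j\tau_j^t$. The term $d_j$ in (14) cancels under $j\leftrightarrow\bar\jmath$. Hence
$$D_s\to\sum_{2u+b+b'=N-1}\frac{e^{i\pi t(b'-b)^2/4N}}{\{b\}!\{b'\}!},$$
where $b=j-u$ and $b'=\bar\jmath-u$ are nonnegative.

Insert (12) at every vertex of $G$. Proposition 4 applies with $d_e=0$, with label $u_v$ at end corners, and with label $N-1-u_v$ at side corners. It gives $\langle G\rangle'=N^{2V-1}Z$.

At the other end $v_1$ of $e_0$, the two integers on the bonds to $f_0,f_1$ already sum to $N-1$. So the other two vanish, and $v_1$ contributes $1/N$ by (3). From now on we omit $v_1$ from the free nodes. We conclude that
$$|J_N(L)|=N^{4V-2}\left|\sum\prod_v\frac{e^{i\pi t_v(b_v'-b_v)^2/4N}}{\{u_v\}!^2\{b_v\}!\{b'_v\}!}\prod_{y,\ell}\frac1{\{k_{y,\ell}\}!}\right|.\tag{16}$$
For the Borromean rings this gives the known values $|J_2|=16$ and $|J_3|=90$.

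Multiply $(u,b,b',k)$ by $\pi/(N-1)$ to get $(\psi,\beta,\beta',\varphi)$. These range over a fixed polytope $\mathcal P$, defined by nonnegativity and the following equations:

- $2\psi_v+\beta_v+\beta'_v=\pi$ for each $v$;
- the $\varphi$'s sum to $\pi$ at each of the $2V-2$ free nodes;
- on each of the $4V-4$ corners not adjacent to $e_0$, they sum to $\psi_v$ for an end and to $\pi-\psi_v$ for a side.

The growth rate of a term is
$$W=\sum_v\big[2\Lambda(\psi_v)+\Lambda(\beta_v)+\Lambda(\beta'_v)\big]+\sum\Lambda(\varphi_{y,\ell}).$$

### 5.2. The maximum of $W$

**Lemma 6.** *$W$ has a unique maximum $z^0$ on $\mathcal P$, and $W(z^0)=\operatorname{Vol}P_0$. At $z^0$ all coordinates lie in $(0,\pi)$, we have $\beta_v=\beta'_v$, and the Hessian is negative definite.*

*Proof.* If $V=2$, the equations force $\psi_{v_0}=\psi_{v_1}$ and determine $\varphi$, with $\sum\Lambda(\varphi)=0$. The maximum is then $8\Lambda(\pi/4)$, the volume of the octahedron $P_0$, and the remaining assertions follow from Lemma 5. Assume $V\ge3$.

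The polyhedron $P_0$ has one ideal vertex for each edge of $G$, and one ideal vertex $p_v$ for each vertex $v$ of $G$. When $p_v=\infty$, its four neighbours form a rectangle. They therefore span a planar quadrilateral $B_v$, the base of a pyramid with apex $p_v$.

The pyramid has base angles $\psi_v^0\in(0,\pi/2)$ at the side corners and $\pi/2-\psi_v^0$ at the end corners. The law of sines gives
$$\tan^2\psi^0_v=\frac{\prod_{\text{sides}}L_\ell}{\prod_{\text{ends}}L_\ell}.\tag{17}$$
The right side is Möbius invariant. If a vertex of $B_v$ is moved to $\infty$, the two infinite lengths cancel.

Cut off all the pyramids. What remains is a convex ideal polyhedron $Q$ with $2V$ vertices. It is not flat, because the plane of $B_v$ contains only four of them. Its faces are the $B_v$ and the faces of $G$, with bigons treated as in Section 3. Since $P_0$ is right-angled, the dihedral angles of $Q$ are $\pi-\psi^0_v$ at side corners and $\psi^0_v$ at end corners.

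Put the vertex corresponding to $e_0$ at $\infty$. The angles $\psi^0$ and $\varphi^0$, with $\beta=\beta'=\pi/2-\psi^0$, define a point $z^0\in\mathcal P$. By (10) and (17),
$$\sum\Lambda(\varphi)\le\operatorname{Vol}Q+2\sum_v(\psi_v-\psi^0_v)\log\tan\psi^0_v.\tag{18}$$
By concavity, the bracket at $v$ in $W$ is at most the volume of the pyramid minus $2(\psi_v-\psi^0_v)\log\tan\psi^0_v$. Adding these inequalities gives $W\le\operatorname{Vol}P_0=W(z^0)$.

By Lemma 5, a null direction of the Hessian fixes $\psi,\beta,\beta'$ and the angles of every $B_v$. The corner equations then fix the remaining angles. So the Hessian is negative definite, and concavity gives uniqueness. ∎

### 5.3. Laplace's method

The linear equations in (16) have integer solutions for every $N$: choose $u,b,b'$ with all $u_v$ equal, and solve along a spanning tree as in Section 4. So the rescaled solutions form a translate of $\pi/(N-1)$ times a fixed lattice.

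By (4) and Lemma 6, the terms outside any neighbourhood of $z^0$ are exponentially negligible. Near $z^0$, use (5) and rescale $z-z^0$ by $\sqrt N$. By dominated convergence, the normalised sum tends to a nonzero multiple of
$$\int\exp\frac1\pi\Big(\frac12\operatorname{Hess}W(X)+\frac i4\sum_vt_v(X_{\beta'_v}-X_{\beta_v})^2\Big)\,dX.$$
This Gaussian integral is nonzero, because its quadratic form has negative definite real part.

It remains to count powers of $N$. Let $M$ be the number of factorials in a term of (16). Their arguments satisfy $2V+(2V-2)+(4V-4)$ linear equations, counting the repetition of each $u_v$. The only dependence is that the node equations and the corner equations have the same sum. Hence $\dim\mathcal P=M-(8V-7)$, and the power of $N$ is
$$4V-2-\tfrac12M+\tfrac12\dim\mathcal P=\tfrac32.$$
Since $\operatorname{Vol}(S^3\setminus L)=2\operatorname{Vol}P_0$, this proves (2). ∎

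## 6. Proof of Theorem 3

### 6.1. A global inequality

Without the rings, $\psi_v$ ranges over all of $[0,\pi]$. Put $g(\psi)=2\Lambda(\psi)+2\Lambda(\pi/2-\psi)$ for $\psi\le\pi/2$, and $g(\psi)=0$ otherwise.

**Lemma 7.** *Let $G$ be as in Theorem 3. Suppose that $\psi\in[0,\pi]^V$ and $\varphi\ge0$ satisfy the node and corner equations, and that some $\psi_v\ge\pi/2$. Then*
$$\sum g(\psi_v)+\sum\Lambda(\varphi)<\operatorname{Vol}P_0.$$

*Proof.* (a) The faces of $G$ correspond to a chain of $n$ equal circles between two concentric circles. Formula (17) gives $\tan\psi^0_v=1/\cos(\pi/n)$.

For $n\ge4$ this lies in $(1,\sqrt2]$. The tangent line to $g$ at $\psi^0_v$ is then decreasing, and its value at $\pi$ is at least
$$g(\pi/3)-\tfrac{3\pi}4\log2>1.69-1.64>0.$$
So this line lies strictly above $g$ on $[0,\pi]$, except at $\psi_v^0$. Adding (18) proves the claim.

For $n=3$, the free nodes are a triangle, a quadrilateral and two bigons. The left side is at most $3\Lambda(\pi/3)+4\Lambda(\pi/4)+2g(\pi/4)<6.6$, whereas $\operatorname{Vol}P_0=2v_8>7.3$.

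(b) The dual of $G$ is a bipartite 3-connected quadrangulation. Adding one diagonal to each of its faces always gives a simplicial triangulation. So every choice of sides is a template.

Exchange sides and ends wherever $\psi_v\ge\pi/2$, replacing $\psi_v$ by $\pi-\psi_v$. The left side is at most the value of the new function $W$ at the resulting point with $\beta=\beta'$. By Lemma 6 and maximality, that value is at most $\operatorname{Vol}P_0$. Equality in the second step forces the point to be the new $z^0$. There $g(\pi-\psi_v)>0$ at the exchanged vertices, so the first step is strict. ∎

### 6.2. An integral for the twists

Take $X_j=\tau_j^t$ in (12), and define $F(2\cos\theta)=e^{iNt\theta^2/4\pi}$ for $|\operatorname{Re}\theta|<\pi$. As $A\to\zeta$ we have $\tau_j^t\to F(C_j)$. For $d_j\neq 0$ we also have
$$\frac{\tau_j^t-\tau_{\bar\jmath}^t}{C_j-C_{\bar\jmath}}\to-\frac{itd_j}{2\{d_j\}}F(C_j)=F'(C_j).$$
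The points $C_j$ coalesce only in pairs, so $D_s$ tends to the divided difference of $F$. By (13) and the residue theorem, this limit is
$$\pm\frac1{\pi i}\int\frac{e^{iNt\theta^2/4\pi}\sin\theta}{2\cos N\theta+2(-1)^N}\prod_{i<u}(2\cos\theta-C_i)\,d\theta.\tag{19}$$
The sign is independent of $u$. The path runs through $-\pi$, $-\pi+i\eta$, $\pi+i\eta$, $\pi$, for any $\eta>0$. Thus $|J_N(K)|$ is given by (16), with each sum over $b_v,b'_v$ replaced by (19).

Write $\xi=(\psi,\varphi)$ and $z=(\xi,\theta)$, and put $\beta=\pi/2-\psi-\theta/2$ and $\beta'=\pi/2-\psi+\theta/2$.

Near $z^0$, the product in (19) is $\{j+u\}!/\{j-u\}!$ with $j=(N-1-N\theta/\pi)/2$. On the horizontal side of the path, the denominator is $e^{-iN\theta}(1+o(1))$. By (5), the full integrand near $z^0$ is a power of $N$ times
$$\big(\kappa_1(z)+o(1)\big)\,e^{N\Phi_t(z)/\pi}\prod_v\sin\theta_v,\qquad\Phi_t=W+i\sum_v\Big(\frac{t_v\theta_v^2}4+\pi\theta_v\Big),$$
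where $\kappa_1$ is holomorphic and nowhere zero.

### 6.3. The saddle point

The function $W$ is even in each $\theta_v$. So $\partial_{\theta_v}W=-\theta_v\nu_v(z)$, where $\nu_v(z^0)>0$. The critical equations of $\Phi_t$ are
$$\partial_\xi W=0,\qquad\theta_v=-\frac{2\pi}{t_v+2i\nu_v(z)}.$$
The implicit function theorem in the parameters $1/t_v$ gives a solution $z_t\to z^0$. It satisfies $0<\operatorname{Im}\theta_v=O(t_v^{-2})$. Use these imaginary parts as the heights $\eta_v$ of the paths.

Call a quantity *negligible* if it is $O(e^{N(\operatorname{Vol}P_0-\delta)/\pi})$, with $\delta>0$ independent of $t$ once all $|t_v|$ are large. Since $\operatorname{Re}\Phi_t(z_t)\to\operatorname{Vol}P_0$, such quantities will not affect the result.

*Localisation.* On the paths, the quotient in (19) is $O(e^{CN/|t_v|})$. By Riemann sums, the product is at most $e^{NU/\pi+o(N)}$, where
$$U(\psi,\theta)=\int_0^\psi\log|2\cos\theta+2\cos2s|\,ds$$
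is continuous.

For real $\theta$ we have $U=\Lambda(\beta)+\Lambda(\beta')$, and $\partial_\theta U$ has the sign of $-\sin2\psi\sin\theta$. So $U$ is largest at $\theta=0$ when $\psi<\pi/2$, and at $\theta=\pm\pi$ when $\psi>\pi/2$. In both cases $2\Lambda(\psi)+U\le g(\psi)$.

By Lemmas 6 and 7, the total exponent on the real domain has its unique maximum at $z^0$. By uniform continuity, the part with $\operatorname{Re}z$ outside a small fixed cube around $z^0$ is negligible.

*From the sum to an integral.* Use lattice coordinates for $\xi$, and place the faces of the cube halfway between lattice points. Apply the Abel–Plana formula in each coordinate. It replaces the sum by an integral over the real segment, plus integrals over rectangular paths of heights $\pm\varepsilon$. The kernels in the latter are bounded on the vertical sides and are $O(e^{-2N\varepsilon})$ on the horizontal sides.

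We have $\operatorname{Re}W(z)\le W(\operatorname{Re}z)+C|\operatorname{Im}z|^2$, and $W<\operatorname{Vol}P_0$ on the boundary of the cube. So for a small fixed $\varepsilon$, every term that uses a rectangular path is negligible.

*The main term.* Translate the $\xi$-cube in the imaginary direction so that the domain passes through $z_t$. The side contributions are negligible for the same reason. On the new domain the real part of $\Phi_t-W$ is affine, so $\operatorname{Re}\Phi_t$ has negative definite Hessian. Its maximum is at $z_t$, where $\sin\theta_v\ne0$.

Laplace's method applies. Each integral (19) carries the same power of $N$ as the sum it replaces, by (15). Hence
$$|J_N(K)|\sim\omega N^{3/2}e^{N\operatorname{Re}\Phi_t(z_t)/\pi},\qquad\omega>0.\tag{20}$$

### 6.4. The critical value is the volume

As in [PW], we eliminate the inner variables first. Let $\xi(\theta)$ be the critical point of $W(\cdot,\theta)$ near $z^0$, and put $\mathcal W(\theta)=W(\xi(\theta),\theta)$. At $z_t$,
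$$2\partial_v\mathcal W+it_v\theta_v=-2\pi i.\tag{21}$$

For small $\theta_v>0$, let $P_\theta$ be the truncated polyhedron of $\Gamma$ with angle $\theta_v$ on the edge stretched from $v$, and angle $0$ on the other edges. By the Andreev–Thurston theorem [Th, Ch. 13], it exists and tends to $P_0$ as $\theta\to0$.

**Claim: $\mathcal W(\theta)=\operatorname{Vol}P_\theta$.** At each $v$, choose a channel $j$ with $\pi d_j/N\to\theta_v$. Insert the tangle that has eigenvalue $r_j$ on this channel and $0$ on the others. We evaluate the result in two ways.

By the fusion formula, its leading coefficient is that of $\langle\Gamma\rangle^U$, with colours $c_j$ and $N-1$, up to factors of polynomial size. Its growth rate is $\operatorname{Vol}P_\theta$ by Theorem 1.

By (12), (14) and (15), it is also, up to factors of polynomial size, the part of the positive sum (16) with $t=0$ and $b'_v-b_v=d_j$. Its growth rate is therefore $\max_\xi W(\xi,\theta)=\mathcal W(\theta)$. This proves the claim.

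By the Schläfli formula, the edge of $P_\theta$ at $v$ has length $-2\partial_v\mathcal W$.

The complement of $L(G,t)$ is built by doubling $P_0$ across its non-truncation faces and gluing the two boundary spheres at each $v$ with $t_v$ half turns [AT, Pu]. Carry out the same construction with $P_\theta$. Each boundary sphere now has two cusps and a cone point of angle $2\theta_v$, and a half turn rotates by $\theta_v$ about that point. We obtain a small deformation of the complete structure in which the strand meridians remain parabolic.

Let $\lambda_v$ and $\mu_v$ be the logarithmic holonomies of the longitude and meridian of the ring at $v$. The construction gives
$$\lambda_v=2i\theta_v,\qquad\mu_v=2\partial_v\mathcal W\pm it_v\theta_v.\tag{22}$$
The sign is an orientation convention common to all $v$. Since $K(G,-t)$ is the mirror image of $K(G,t)$, we may take it to be $+$.

We now use the following theorem of Thurston and Neumann–Zagier [Th, NZ].

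- The structures near the complete one, with the strand cusps complete, are parametrised holomorphically by $\lambda$.
- There is a holomorphic function $\Psi$ with $\partial\Psi/\partial\lambda_v=\mu_v/2$ and $\Psi(0)=i\operatorname{Vol}(S^3\setminus L)$.
- If all $\mu_v=\pm2\pi i$, then filling along the meridians gives a hyperbolic manifold of volume $\operatorname{Im}\Psi-\frac12\sum\operatorname{Re}\lambda_v\operatorname{Im}\mu_v$.

The parameter neighbourhood depends only on the parities of the $t_v$.

By analytic continuation, (22) holds for all small complex $\theta$. Integrating gives $\Psi=2i\mathcal W-\frac12\sum t_v\theta_v^2$. Equation (21) says exactly that $\mu_v=-2\pi i$, and the filled manifold is $S^3\setminus K$. So $K$ is hyperbolic, and
$$\operatorname{Vol}(S^3\setminus K)=2\operatorname{Re}\mathcal W-\tfrac12\sum_v t_v\operatorname{Im}(\theta_v^2)-2\pi\sum_v\operatorname{Im}\theta_v=2\operatorname{Re}\Phi_t(z_t).$$
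Together with (20), this proves Theorem 3. ∎

## References

- [AT] I. Agol, D. Thurston, appendix to M. Lackenby, *The volume of hyperbolic alternating link complements*, Proc. London Math. Soc. 88 (2004).
- [CZ] Q. Chen, S. Zhu, *On the asymptotic expansions of various quantum invariants II*, preprint (2023).
- [Co] F. Costantino, *6j-symbols, hyperbolic structures and the volume conjecture*, Geom. Topol. 11 (2007).
- [CGV] F. Costantino, F. Guéritaud, R. van der Veen, *On the volume conjecture for polyhedra*, Geom. Dedicata 179 (2015); arXiv:1403.2347.
- [FKP] D. Futer, E. Kalfagianni, J. Purcell, *Dehn filling, volume, and the Jones polynomial*, J. Differential Geom. 78 (2008).
- [IMP] D. Ibarra, E. McQuire, J. Purcell, *Augmented links, shadow links, and the TV volume conjecture: a geometric perspective*, arXiv:2506.09296.
- [Ka] R. Kashaev, *The hyperbolic volume of knots from the quantum dilogarithm*, Lett. Math. Phys. 39 (1997).
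- [KL] L. Kauffman, S. Lins, *Temperley–Lieb Recoupling Theory and Invariants of 3-Manifolds*, Princeton, 1994.
- [Le] G. Leibon, *Characterizing the Delaunay decompositions of compact hyperbolic surfaces*, Geom. Topol. 6 (2002).
- [Ma] G. Masbaum, *Skein-theoretical derivation of some formulas of Habiro*, Algebr. Geom. Topol. 3 (2003).
- [MWYY] Y. Meng, B. Wu, T. Yang, Y. Yang, *On the Volume Conjectures for Dehn-filled 3-manifolds along fundamental shadow link complements with big volume*, arXiv:2611.08517.
- [MM] H. Murakami, J. Murakami, *The colored Jones polynomials and the simplicial volume of a knot*, Acta Math. 186 (2001).
- [Mu] J. Murakami, *Complexified tetrahedrons, fundamental groups, and volume conjecture for double twist knots*, preprint.
- [NZ] W. Neumann, D. Zagier, *Volumes of hyperbolic three-manifolds*, Topology 24 (1985).
- [Oh] T. Ohtsuki, *On the asymptotic expansion of the Kashaev invariant of the $5_2$ knot*, Quantum Topol. 7 (2016), and its sequels on six crossings (with Y. Yokota) and seven crossings.
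- [PW] J. H. Pan, R. Wong, *Uniform asymptotic expansions for the discrete Chebyshev polynomials*, arXiv:1110.2839.
- [Pu] J. Purcell, *An introduction to fully augmented links*, Contemp. Math. 541 (2011).
- [Ri] I. Rivin, *Euclidean structures on simplicial surfaces and hyperbolic volume*, Ann. of Math. 139 (1994).
- [Th] W. Thurston, *The Geometry and Topology of Three-Manifolds*, Princeton lecture notes.
- [V1] R. van der Veen, *Proof of the volume conjecture for Whitehead chains*, arXiv:math/0611181.
- [V2] R. van der Veen, *The volume conjecture for augmented knotted trivalent graphs*, arXiv:0805.0094.
- [Yo] Y. Yokota, *On the volume conjecture for hyperbolic knots*, preprint (2000).
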